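\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\calG{\mathcal{G}}
\def\calP{\mathcal{P}}
\def\calR{\mathcal{R}}
\def\eps{\varepsilon}
\def\bpi{\boldsymbol{\pi}}

\begin{document}

\title{Long-range order for the four-state\\ Anti-Ferromagnetic Potts Model on $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the anti-ferromagnetic Potts model with $q=4$ spins on the cubic lattice~$\Z^3$. The model has been expected since 1980 to order at low temperature, but for $q\geq4$ order on $\Z^d$ has been proved only when $d$ is very large. We show that the model on $\Z^3$ has long-range order whenever $\lambda=\exp(-\beta)$ is at most $1/1000$. Thus there are at least six ergodic Gibbs measures, and strong spatial mixing fails. The result includes $\lambda=0$, where it gives six measures of maximal entropy on the proper $4$-colourings of~$\Z^3$. The proof rests on a sharp lower bound for the order parameter in terms of the correlations along an edge and across a face of the lattice.
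\end{abstract}

\section{Introduction and statement of results}

\subsection{The anti-ferromagnetic Potts model}

A configuration $\sigma$ gives each vertex of $\Z^d$ a spin, or colour, from $\{1,\ldots,q\}$. Let $\lambda=\exp(-\beta)\in[0,1]$, where $\beta$ is the inverse temperature. A probability measure on configurations is a \emph{Gibbs measure} if the following holds for every finite region~$R$. Given the spins outside $R$, each assignment of spins to $R$ has probability proportional to $\lambda^{\rm mon}$, where ${\rm mon}$ counts the monochromatic edges that meet~$R$. When $\lambda=0$ the measure is required to live on proper colourings, and these conditional distributions are uniform. Except in the discussion of earlier work, $d=3$.

\subsection{Long-range order}

Let $v_1,\ldots,v_q\in\R^{q-1}$ be the unit vectors of a regular simplex, so $v_i\cdot v_j=-1/(q-1)$ for $i\neq j$. Put $S_x=v_{\sigma_x}$, and write $(-1)^x$ for $(-1)^{x_1+x_2+x_3}$. We call a measure \emph{periodic} if it is invariant under the translations that preserve parity, and \emph{ergodic} if it is also ergodic for them. The \emph{staggered magnetisation} of a periodic measure $\mu$ is
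$$m(\mu)=\tfrac12\bigl(\E_\mu[S_0]-\E_\mu[S_{e_1}]\bigr),$$
where $e_1,e_2,e_3$ are the coordinate vectors. The model has \emph{long-range order} if $m(\mu)\neq0$ for some periodic Gibbs measure. In such a measure the even and odd vertices use the colours with different frequencies.

The case $\lambda=0$ needs some care. For $q\leq d+1$ there are frozen colourings, which cannot be altered on any finite set~\cite{abcms}, and each of these gives a trivial Gibbs measure. We therefore ask for measures of \emph{maximal entropy}. These are the periodic measures on proper colourings whose entropy per vertex is as large as possible.

\subsection{Uniqueness and mixing}

Strong spatial mixing is exponential decay of the influence of a boundary spin, uniformly over regions and boundary configurations. It implies that the Gibbs measure is unique, and it follows from $O(n\log n)$ mixing of Glauber dynamics, uniformly over regions of size $n$ and their boundary configurations~\cite{dsvw}. Long-range order rules out all three properties.

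\subsection{Context and statement of results}

The basic problem is to decide which parameters give uniqueness and which give order. Salas and Sokal~\cite{ss} obtained uniqueness for large $q$ from Dobrushin's condition. Goldberg, Martin and Paterson~\cite{gmp} reduced the number of colours needed at zero temperature, and Goldberg, Jalsenius, Martin and Paterson~\cite{gjmp} treated all temperatures on~$\Z^2$.

On the ordered side, Banavar, Grest and Jasnow~\cite{bgj} predicted a phase transition on $\Z^3$ for both $q=3$ and $q=4$. For $q=4$, simulations place it near $\lambda=0.22$~\cite{yo}. The rigorous results use contours and need high dimension. For $q=3$ they are due to Peled~\cite{peled} and Galvin, Kahn, Randall and Sorkin~\cite{gkrs} when $\lambda=0$, and to Feldheim and Spinka~\cite{fs} when $\lambda>0$. The case $q\geq4$, in which colourings have no height function, was posed as a central problem in~\cite{fs,gkrs}. Peled and Spinka~\cite{ps1,ps2} solved it for large~$d$. We collect these results below.

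\begin{proposition}
The anti-ferromagnetic Potts model on $\Z^d$ has strong spatial mixing if
\begin{enumerate}
\item[(i)] $q>4d(1-\lambda)$, or
\item[(ii)] $d=2$ and $q\geq6$, or
\item[(iii)] $d=3$, $q\geq10$ and $\lambda=0$.
\end{enumerate}
It has long-range order if $q\geq3$, $d$ is sufficiently large in terms of $q$, and $\lambda$ is sufficiently small.
\end{proposition}

Our main result establishes the ordered phase for four colours in the physical dimension.

\begin{theorem}\label{thm:main}
Let $q=4$ and $0\leq\lambda\leq1/1000$. The anti-ferromagnetic Potts model on $\Z^3$ has at least six distinct ergodic Gibbs measures $\mu$ with $|m(\mu)|\geq1/50$. If $\lambda=0$, they can be chosen to have maximal entropy.
\end{theorem}

The analytic part of the proof does not refer to the Potts model, so we state it separately. The \emph{roots} are the vectors $\pm e_i$ and $\pm e_i\pm e_j$ with $i\neq j$. For a root $u$, let $\theta_u$ be the reflection in the \emph{mirror} $\{x:u\cdot x=0\}$. These reflections generate the group $W$ of signed permutations of the coordinates.

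\begin{definition}
A function $G:\Z^3\to\R$ is \emph{mirror positive} if it is positive definite and $W$-invariant, and
\begin{equation}\label{eq:mp}
\sum_{x,y}f(x)\overline{f(y)}\,G(x-\theta_uy)\geq0
\end{equation}
for every root $u$ and every finitely supported $f:\{x\in\Z^3:u\cdot x\geq0\}\to\mathbb{C}$.
\end{definition}

A positive definite $G$ has the form $G(x)=\int e^{ik\cdot x}\,d\nu(k)$ for a finite measure $\nu$ on $\T^3=(\R/2\pi\Z)^3$, its \emph{spectral measure}. Put $M(G)=\nu(\{0\})$. This is the limit, over growing cubes $\Lambda$, of $|\Lambda|^{-2}\sum_{x,y\in\Lambda}G(x-y)$.

Throughout, $c_i=\cos k_i$ and $\gamma=(c_1+c_2+c_3)/3$. The Green's function of simple random walk is
$$g(x)=\int_{\T^3}\frac{\cos(k\cdot x)}{1-\gamma}\,\frac{dk}{(2\pi)^3}.$$
The values that we need are known in closed form~\cite{watson,gb}:
$$g(0)=1.516386\ldots,\qquad g(1,1,0)=\frac{5}{12}\,g(0)-\frac{9}{2\pi^2g(0)}=0.331148\ldots.$$
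Let $C_*=g(0)+\frac34g(1,1,0)$. Then $1.7647<C_*<1.76475$.

\begin{theorem}\label{thm:ineq}
If $G$ is mirror positive and $G(0)=1$, then
$$\tfrac74\,M(G)\;\geq\;1+\tfrac34\,G(1,1,0)-C_*\bigl(1-G(1,0,0)\bigr).$$
\end{theorem}

Equality holds for $G=g/g(0)$.

The range of $\lambda$ in Theorem~\ref{thm:main} is much smaller than the simulations suggest, and we do not show that there are exactly six phases. We also leave open the case $q=5$ on $\Z^3$, and the conjecture recorded in~\cite{gjmp} that $q=3$ is disordered on $\Z^2$ at every positive temperature.

\subsection{The method}

The infrared bound of Fr\"ohlich, Simon and Spencer~\cite{fss} uses reflections in planes that lie between vertices. The Potts anti-ferromagnet is not reflection positive in those planes. We use only mirrors that pass through vertices, including the diagonal ones.

The spectral representations coming from such mirrors are classical; our treatment starts from that of Aizenman and Duminil-Copin~\cite[Section 5.3]{adc}. Qiu~\cite{qiu} has recently used the same mirrors to study rotational invariance. The idea of feeding short-range correlations into an infrared argument goes back at least to Kennedy, Lieb and Shastry~\cite{kls}.

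There are two difficulties. First, different mirrors need different boundary conditions, and these might select different Gibbs measures. Section~\ref{sec:rp} shows that they can be made to select the same two-point function.

Second, the correlation along an edge is too weak by itself. For $4$-colourings it is $1/3$. The mirror positive function $g/g(0)$ has $M=0$ and the larger edge correlation $0.3405\ldots$. We therefore use the correlation across a face as well. For $g/g(0)$ this is $0.2183\ldots$, while for $4$-colourings we show that it is at least $5/21=0.2380\ldots$. Theorem~\ref{thm:ineq}, proved in Section~\ref{sec:ineq}, turns this excess into long-range order.

\section{Reflection positivity}\label{sec:rp}

In this section $\lambda\in(0,1)$. A measure $\mu$ is \emph{$u$-positive} if it is $\theta_u$-invariant and
$\E_\mu[f\cdot\overline{f\circ\theta_u}]\geq0$
for every function $f$ of finitely many spins in $\{x:u\cdot x\geq0\}$. This property is preserved by mixtures and weak limits. For translation-invariant $\mu$, put
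$$G_\mu(x)=(-1)^x\,\E_\mu[S_0\cdot S_x].$$

\subsection{Perturbing the model}

Let $K\in\ell^1(\Z^3)$ be real and even, with Fourier transform $\hat K$. The \emph{$K$-model} has the extra weight $\exp\bigl(\sum_{x,y}K(x-y)\,S_x\cdot S_y\bigr)$. Let $\calG(K)$ be its set of translation-invariant Gibbs measures.

For translation-invariant $\mu$, write $\langle K,\mu\rangle=\sum_xK(x)\E_\mu[S_0\cdot S_x]$. Let $h(\mu)$ be the entropy per vertex, and let $\eps(\mu)$ be the probability that an edge is monochromatic, averaged over the three directions. We use the following standard facts about absolutely summable interactions~\cite[Chapters 4, 15 and 16]{georgii}.
\begin{itemize}
\item $\calG(K)$ is non-empty, compact and convex. It is the set of translation-invariant measures that maximise $h(\mu)+3\eps(\mu)\log\lambda+\langle K,\mu\rangle$.
\item If $K_n\to K$ in $\ell^1$ and $\mu_n\in\calG(K_n)$, then every limit point of $(\mu_n)$ is in $\calG(K)$.
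\item Every limit point of the $K$-model on tori $\Z^3/L\Gamma$ is in $\calG(K)$. Here $\Gamma$ is a sublattice of finite index, $L\to\infty$, and $K$ is periodised.
\end{itemize}
Comparing two maximisers shows that
\begin{equation}\label{eq:mono}
\langle K',\mu'\rangle\geq\langle K',\mu\rangle\qquad\text{for }\mu\in\calG(K),\ \mu'\in\calG(K+K').
\end{equation}

Up to symmetry there are two roots. We complete each to an orthogonal triple,
$$(u,u',u'')=(e_1,e_2,e_3)\quad\text{or}\quad(e_1+e_2,\ e_1-e_2,\ e_3).$$
Let $W_u$ be the group generated by $\theta_u,\theta_{u'},\theta_{u''}$. A \emph{$u$-polynomial} is a real polynomial in $\cos(k\cdot u')$ and $\cos(k\cdot u'')$. Define
$$D(k)=\sum_{|z|^2=1}(1-\cos k\cdot z),\qquad D'(k)=\sum_{|z|^2=2}(1-\cos k\cdot z),$$
where $z$ ranges over $\Z^3$. Fix a dense sequence $(a_j,s_j)_{j\geq1}$ in $[1,2]\times[0,1]$ and put $D_j=a_j+D+s_jD'$. The kernel with Fourier transform $1/D_j$ is the Green's function of a killed random walk, and has $\ell^1$-norm $1/a_j\leq1$.

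Say that $K$ is \emph{$u$-admissible} if $\hat K=\sum_jp_j/D_j$, where the $p_j$ are non-negative $u$-polynomials and, for some $\delta>0$, all but finitely many satisfy $p_j=\delta2^{-j}$.

\begin{lemma}\label{lem:torus}
If $K$ is $u$-admissible, then $\calG(K)$ contains a measure that is $u$-positive and $W_u$-invariant.
\end{lemma}

\begin{proof}
Consider the torus $\Z^3/L(\Z u+\Z u'+\Z u'')$ with $L$ large and even. The $K$-model on it is $W_u$-invariant. Put $N=L|u|^2$, and call $\{x:u\cdot x\equiv n\bmod N\}$ the $n$th layer. The reflection $\theta=\theta_u$ fixes layers $0$ and $N/2$ pointwise. It exchanges the half $T^+$, consisting of layers $0,\ldots,N/2$, with the opposite half. It suffices to show that $\E[f\cdot\overline{f\circ\theta}]\geq0$ for functions $f$ of the spins in $T^+$. On a fixed torus we may, by a limit, suppose that only finitely many $p_j$ are non-zero.

Let $b_j$ be the kernel on the torus with Fourier transform $\sqrt{p_j}$. It is real, even and supported in layer~$0$. Let the $\phi_j$ be independent centred $\R^{q-1}$-valued Gaussian fields, whose coordinates are independent and have covariance with Fourier transform $2/D_j$. Averaging
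$$\exp\Bigl(\sum_j\sum_x(b_j*\phi_j)(x)\cdot S_x\Bigr)$$
over these fields gives the extra weight of the $K$-model.

The joint density of $\sigma$ and the fields is a $\theta$-invariant product of positive factors. Each factor involves the variables of just one half, with one exception. If $u=e_1+e_2$, a pair $\{x,x+u\}$ can straddle layer $0$ or layer $N/2$. Such a pair has the form $\{y,\theta y\}$, and it contributes the factor $\exp\bigl(\frac12s_j\,\phi_j(y)\cdot\phi_j(\theta y)\bigr)$ with $s_j\geq0$.

Expand the exceptional factors in power series. The density becomes a sum of terms $\Psi\cdot(\Psi\circ\theta)$, where $\Psi$ is a real function of the variables in~$T^+$. Fix the variables in layers $0$ and $N/2$, and integrate over the others. Each term then contributes $|\int f\Psi|^2\geq0$.
\end{proof}

\subsection{One two-point function for all mirrors}

The next lemma uses a small perturbation that is admissible for every mirror. It can be varied in so many directions, while staying admissible, that the $u$-positive measures must realise the two-point function of any symmetric Gibbs measure.

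\begin{lemma}\label{lem:select}
There is a $W$-invariant $\mu\in\calG(0)$ such that, for $u=e_1$ and for $u=e_1+e_2$, some $u$-positive $\mu_u\in\calG(0)$ has $G_{\mu_u}=G_\mu$. In particular, $G_\mu$ is mirror positive.
\end{lemma}

\begin{proof}
For $\delta>0$ let $\hat K_\delta=\delta\sum_j2^{-j}/D_j$. This kernel is $W$-invariant, so by averaging there is a $W$-invariant $\mu^\delta\in\calG(K_\delta)$. Fix $u$, and let $\calR$ be the compact convex set of $u$-positive, $W_u$-invariant measures in $\calG(K_\delta)$. Let $V$ be the real vector space of kernels spanned by those with Fourier transform $p/D_j$, where $p$ is a $u$-polynomial.

Take $K'\in V$. For small $t>0$ the kernel $K_\delta+tK'$ is $u$-admissible. Lemma~\ref{lem:torus} gives a $u$-positive, $W_u$-invariant measure in $\calG(K_\delta+tK')$. Apply~\eqref{eq:mono} to it and let $t\downarrow0$ along a subsequence. We obtain
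$$\max_{\mu'\in\calR}\langle K',\mu'\rangle\geq\langle K',\mu^\delta\rangle\qquad\text{for every }K'\in V.$$
The functionals $\langle\cdot,\mu'\rangle$ with $\mu'\in\calR$ form a convex set that is compact for pointwise convergence on~$V$. By the Hahn--Banach separation theorem, this set contains $\langle\cdot,\mu^\delta\rangle$. Thus some $\mu^\delta_u\in\calR$ satisfies $\langle K',\mu^\delta_u\rangle=\langle K',\mu^\delta\rangle$ for all $K'\in V$.

Let $\eta_u$ and $\eta$ be the spectral measures of $x\mapsto\E[S_0\cdot S_x]$ under $\mu_u^\delta$ and $\mu^\delta$. They give the same integral to every function in the uniform closure of $\{\hat K':K'\in V\}$. This closure contains $p/(a+D+sD')$ for all $(a,s)\in[1,2]\times[0,1]$. Differentiating in $a$ and $s$ at $(1,0)$ shows that it contains
$$p\,(D')^b\,(1+D)^{-n}\qquad(n>b\geq0).$$
These functions span an algebra that vanishes nowhere.

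We check that the algebra separates the orbits of $W_u$ on $\T^3$. If $u=e_1$, its values at $k$ determine $c_2$, $c_3$ and $D$, and hence $c_1$. If $u=e_1+e_2$, they determine $c_3$, $\cos(k_1-k_2)$,
$$D=6-2(c_1+c_2+c_3)\quad\text{and}\quad D'=12-4(c_1c_2+c_1c_3+c_2c_3).$$
From these we recover $\{c_1,c_2\}$ and $\sin k_1\sin k_2$. This gives $(k_1,k_2)$ up to exchange and simultaneous negation, as required.

By the Stone--Weierstrass theorem, $\eta_u$ and $\eta$ agree on continuous $W_u$-invariant functions. Both measures are $W_u$-invariant, so they are equal. Hence $G_{\mu_u^\delta}=G_{\mu^\delta}$. Letting $\delta\downarrow0$ along a subsequence gives $\mu$ and the measures $\mu_u$.

Finally, reflections preserve parity. So $u$-positivity of $\mu_u$, applied to the coordinates of $\sum_xf(x)(-1)^xS_x$, gives~\eqref{eq:mp} for our two roots. The other roots follow by $W$-invariance.
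\end{proof}

\subsection{Bounding the short-range correlations}

The first estimate uses the Ising embedding of Ferreira and Sokal~\cite{fersok}.

\begin{lemma}\label{lem:edge}
Every $\mu\in\calG(0)$ has $\eps(\mu)\leq\lambda/(q-1+\lambda)$.
\end{lemma}

\begin{proof}
Take the model on an even torus and delete an edge $xy$. Condition on the set of vertices with colours in $\{1,2\}$, and on all other colours. Exchanging $1$ and $2$ on the odd vertices turns what remains into a ferromagnetic Ising model. Griffiths' first inequality gives
$$\Pr(\sigma_x=\sigma_y=1)\leq\Pr(\sigma_x=1,\sigma_y=2).$$
By colour symmetry, the odds of $\sigma_x=\sigma_y$ are at most $1/(q-1)$. Restoring the edge multiplies these odds by $\lambda$. This proves the bound for torus limits.

Now let $\mu'$ be a torus limit with parameter $\lambda'>\lambda$. Comparing maximisers, as in~\eqref{eq:mono}, gives $\eps(\mu)\leq\eps(\mu')$. Let $\lambda'\downarrow\lambda$.
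\end{proof}

The second estimate applies reflection positivity to a function that is not linear in the spins. This is why it contains information that mirror positivity of $G_\mu$ does not.

\begin{lemma}\label{lem:face}
Let $q=4$, let $\mu$ be as in Lemma~\ref{lem:select}, and put $\eps=\eps(\mu)$. Then
$$G_\mu(1,0,0)=\frac{1-4\eps}{3},\qquad G_\mu(1,1,0)\geq\frac5{21}-\frac{16}{7}\,\eps .$$
\end{lemma}

\begin{proof}
We have $S_x\cdot S_y=(4\cdot1_{\sigma_x=\sigma_y}-1)/3$, which gives the first formula.

For the second, work under $\mu_u$ with $u=e_1+e_2$. Since $G_{\mu_u}=G_\mu$, each edge is monochromatic with probability $\eps$. Also, any two opposite corners of a face have equal colours with probability
$$A=\tfrac14\bigl(1+3G_\mu(1,1,0)\bigr).$$
Consider the face with corners $a=0$, $x=e_1$, $b=e_1-e_2$ and $\theta_ux=-e_2$. The corners $a$ and $b$ lie on the mirror. Let $\ell\in\{2,3\}$ be the number of colours not used at $a$ or $b$, and put
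$$\psi_i=\frac{1_{i\notin\{\sigma_a,\sigma_b\}}}{\ell},\qquad f_i=1_{\sigma_x=i}-\psi_i .$$
Since $\sum_i\psi_i^2=1/\ell$, we get from $u$-positivity that
$$0\leq\sum_i\E[f_i\cdot(f_i\circ\theta_u)]=A-2\,\E[\psi_{\sigma_x}]+\E[1/\ell].$$
Now $\psi_{\sigma_x}=1/\ell$ unless $xa$ or $xb$ is monochromatic, and $1/\ell\leq1/2$. Hence $\E[\psi_{\sigma_x}]\geq\E[1/\ell]-\eps$, and
$$A\geq\E[1/\ell]-2\eps=\frac A3+\frac{1-A}2-2\eps .$$
Thus $A\geq(3-12\eps)/7$, which is the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:ineq}}\label{sec:ineq}

Fix a mirror positive $G$ with spectral measure $\nu$, and write $\bpi=(\pi,\pi,\pi)$. We show that $\nu$ has a density $\hat G$ away from $0$ and $\bpi$, and that $(1-\gamma)\hat G$ is monotone in each $c_i$. The theorem will then follow from a correlation inequality for independent random variables.

\subsection{The spectral density along lines}

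Let $\calP$ be the class of functions on $(-1,1)$ of the form
$$f(c)=\int_{[-1,1]}\frac{d\rho(b)}{1-bc},$$
with $\rho$ a finite non-negative measure. Since $\rho$ has mass $f(0)$, weak compactness shows that $\calP$ is closed under pointwise limits.

\begin{lemma}\label{lem:lines}
On $\T^3\setminus\{0,\bpi\}$, the measure $\nu$ has a continuous density $\hat G$ with respect to $dk/(2\pi)^3$. For every root $u$ and every $k'\in\R^3$ orthogonal to $u$, there is an $f\in\calP$ such that $\hat G(k'+tu)=f(\cos t)$ for $0<t<\pi$.
\end{lemma}

\begin{proof}
Write $k=k'+tu$ with $k'\perp u$, so that $\theta_u$ acts by $t\mapsto-t$. Let $\chi$ be a smooth real function on $u^\perp$ whose support has diameter less than~$1$. The map $(k',t)\mapsto k$ is injective from $\operatorname{supp}\chi\times\R/2\pi\Z$ to $\T^3$. This is because the projection of $2\pi\Z^3$ to $u^\perp$ has no non-zero vector shorter than $\sqrt2\,\pi$.

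For $a_0,\ldots,a_n\in\mathbb C$, the function $\varphi(k)=\chi(k')\sum_ja_je^{ijt}$, extended by zero, is smooth on $\T^3$. It equals $\sum_xf(x)e^{ik\cdot x}$ for a summable $f$ supported on $0\leq u\cdot x\leq n$. Inequality~\eqref{eq:mp} extends to summable $f$, and says that $\int\varphi(k)\overline{\varphi(\theta_uk)}\,d\nu\geq0$. That is,
$$\sum_{j,l}a_j\overline{a_l}\,\tau_{j+l}\geq0,\qquad\text{where }\tau_j=\int\chi(k')^2e^{ijt}\,d\nu .$$
The sequence $(\tau_j)$ is real, even and bounded. By Hamburger's theorem, $\tau_j=\int r^{|j|}\,d\rho(r)$ for a finite non-negative measure $\rho$ on $[-1,1]$. So the $t$-marginal of $\chi^2\nu$ is a mixture of point masses at $0$ and $\pi$ and of Poisson kernels $(1-r^2)/(1+r^2-2r\cos t)$. For $t\notin\pi\Z$ it therefore has density $f_\chi(\cos t)$ with $f_\chi\in\calP$.

Call $u$ \emph{good} at $k$ if $t\notin\pi\Z$. Every $f\in\calP$ satisfies
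$$\Bigl|\frac{d}{dt}f(\cos t)\Bigr|\leq\frac{|\sin t|}{1-|\cos t|}\,f(\cos t).$$
So if $u$ is good at $k$, there is a constant $C$ such that
\begin{equation}\label{eq:harnack}
\Bigl|\int\partial_u\zeta\,d\nu\Bigr|\leq C\int\zeta\,d\nu
\end{equation}
for all $\zeta=\chi(k')^2\psi(t)$ supported near $k$, with $\psi\geq0$ smooth. A fine partition of unity in $k'$ extends this to all smooth $\zeta\geq0$ supported near~$k$.

If $k\notin\{0,\bpi\}$, the good roots span $\R^3$. Indeed, suppose that some coordinate, say $k_1$, is not $0$ or $\pi$. Then $e_1$ is good, and so is at least one of $e_1\pm e_j$ for each $j\neq1$. Otherwise all coordinates are $0$ or $\pi$ and one of them, say $k_1$, differs from the other two. Then all of $e_1\pm e_2$ and $e_1\pm e_3$ are good.

By~\eqref{eq:harnack}, the mollifications $\nu_n$ of $\nu$ satisfy $|\nabla\nu_n|\leq C'\nu_n$ near $k$, with $C'$ independent of~$n$. They have bounded mass, so they are locally bounded and uniformly Lipschitz. Hence $\nu$ has a continuous density near $k$. The last assertion follows by letting $\chi^2$ run through an approximate identity.
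\end{proof}

By $W$-invariance, $\hat G$ is a symmetric function of $(c_1,c_2,c_3)$. Taking $u=e_i$ shows that it belongs to $\calP$ as a function of each $c_i$.

\subsection{Comparing two coordinates}

We now use the diagonal mirrors to compare points with the same value of $\gamma$.

\begin{lemma}\label{lem:schur}
Away from $0$ and $\bpi$, if $c_1+c_2$ and $c_3$ are held fixed, then $\hat G$ is a non-decreasing function of $c_1c_2$.
\end{lemma}

\begin{proof}
By continuity we may fix $k_3\in(0,\pi)$. Put $k_1=p+r$ and $k_2=p-r$, and let $x=\cos p$ and $y=\cos r$. By $W$-invariance, $\hat G=f(x,y)$ for a continuous function $f$ on $[-1,1]^2$ with
$$f(x,y)=f(y,x)=f(-x,-y).$$
Lemma~\ref{lem:lines} with $u=e_1\pm e_2$ shows that $f$ is in $\calP$ in each variable. Also
\begin{equation}\label{eq:xy}
c_1+c_2=2xy,\qquad c_1c_2=x^2+y^2-1 .
\end{equation}

We first show that $f$ is analytic for complex $|x|,|y|<1$, by the usual proof of the flat tube theorem. For $|b|\leq1$ and $\xi=\xi_1+i\xi_2$ with $|\xi_2|<\pi/2$,
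$$\Bigl|\frac1{1-b\tanh\xi}\Bigr|=\frac{|\cosh\xi|}{|\cosh\xi-b\sinh\xi|}\leq\frac1{(1-b\tanh\xi_1)\cos\xi_2}.$$
Here we bounded the denominator below by its real part. Hence
$$\Phi(\xi,\eta)=e^{-\xi^2-\eta^2}f(\tanh\xi,\tanh\eta)$$
extends in each variable separately to the strip of half-width $\pi/2$, with Gaussian decay in smaller strips. Shifting contours shows that $|\hat\Phi(\alpha,\alpha')|\leq C_a\exp(-a\max(|\alpha|,|\alpha'|))$ for every $a<\pi/2$. By Fourier inversion, $\Phi$ is analytic for $|\operatorname{Im}\xi|+|\operatorname{Im}\eta|<\pi/2$. The map $\tanh$ takes the strip $|\operatorname{Im}\xi|<\pi/4$ conformally onto the unit disc, which proves the assertion.

Write $f=\sum_{m,n}f_{m,n}x^my^n$. Then $f_{m,n}=f_{n,m}$, and $f_{m,n}=0$ when $m+n$ is odd. So
\begin{equation}\label{eq:expand}
f(x,y)=A_0(xy)+\sum_{l=2,4,\ldots}A_l(xy)\,(x^l+y^l),\qquad A_l(s)=\sum_{n\geq0}f_{n+l,n}\,s^n .
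\end{equation}
We claim that $A_l(s)\geq0$ for even $l$ and $-1<s<1$.

For $y\in(-1,1)$, let $\rho_y$ be the measure representing $f(\cdot,y)\in\calP$. Comparing coefficients of $x^m$ gives
\begin{equation}\label{eq:moments}
\int b^m\,d\rho_y(b)=\sum_nf_{m,n}\,y^n .
\end{equation}
For $b\in[-1,1]$, let $B$ be the average of $N$ independent signs, each with mean $b$. Each probability $\Pr_b(B=z)$ is a polynomial in $b$ that is non-negative on $[-1,1]$. Therefore
$$I_N=\sum_z\int b^l\,{\Pr}_b(B=z)\,d\rho_{sz}(b)\geq0 ,$$
where $z$ ranges over the possible values of $B$. Expanding the $n$th power of $B$ gives
$$\sum_zz^n\,{\Pr}_b(B=z)=\sum_{m\leq n}\omega_N(n,m)\,b^m .$$
Here $\omega_N(n,m)$ is the probability that, in $n$ independent uniform draws from $\{1,\ldots,N\}$, exactly $m$ values occur an odd number of times. Using~\eqref{eq:moments},
$$I_N=\sum_{n\geq0}s^n\sum_{m\leq n}\omega_N(n,m)\,f_{m+l,n}.$$
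As $N\to\infty$ we have $\omega_N(n,n)\to1$. Choose $R<1$ with $R^2>|s|$. Cauchy's estimate bounds the inner sum by a constant times $R^{-2n}$. By dominated convergence $I_N\to A_l(s)$, and the claim follows.

For even $l$ and fixed $xy$, the quantity $x^l+y^l$ is non-decreasing in $x^2+y^2$. The lemma now follows from~\eqref{eq:xy} and~\eqref{eq:expand}, and from continuity at the boundary of the square.
\end{proof}

\begin{lemma}\label{lem:F}
On $(-1,1)^3$, the function $F=(1-\gamma)\hat G$ is non-increasing in each $c_i$.
\end{lemma}

\begin{proof}
Use the coordinates $z_i=1-c_i$. For $\delta>0$ put
$$H=\frac1{\hat G+\delta},\qquad R=\frac{H}{z_1+z_2+z_3}.$$
A non-zero $f\in\calP$ satisfies $ff''\geq2(f')^2$ by the Cauchy--Schwarz inequality, so $1/f$ is concave. Thus $H$ is positive and concave in each $z_i$. We show that $R(t,z_2,z_3)$ is non-increasing in $t$ for all $z_2,z_3\in[0,2)$. Letting $\delta\downarrow0$ then proves the lemma.

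We use induction on the number of non-zero entries of $(z_2,z_3)$. If there are none, the statement is that $H(t,0,0)/t$ is non-increasing on $(0,2)$. This holds for any positive concave function.

Otherwise, suppose by symmetry that $z_2>0$. For small $t>0$,
$$R(t,z_2,z_3)\leq R(0,z_2+t,z_3)\leq R(0,z_2,z_3).$$
The first inequality is Lemma~\ref{lem:schur}. The second is the inductive hypothesis for the line on which the two fixed coordinates are $0$ and $z_3$.

Now suppress $z_2$ and $z_3$ from the notation, and put $a=z_2+z_3$. The concave function $H(t)-R(0)(t+a)$ vanishes at $0$ and is non-positive for small $t$. So it is non-positive throughout, and $R(t_0)\leq R(0)$ for every $t_0$. The concave function $H(t)-R(t_0)(t+a)$ is therefore non-negative at $0$, and it vanishes at $t_0$. Hence $R(t)\geq R(t_0)$ for $0\leq t\leq t_0$.
\end{proof}

\subsection{A correlation inequality}

In this subsection $\E$ is expectation over uniform $k\in\T^3$, so the $c_i$ are independent with mean zero. Put
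$$P=1+\tfrac14(c_1c_2+c_1c_3+c_2c_3),\qquad w=\frac{P}{1-\gamma}.$$
Then $w>0$ and $\E[w]=C_*$. If $w$ were increasing in each $c_i$, the next lemma would be Harris's inequality. It is not increasing near $\bpi$, but a suitable partial average of it is.

\begin{lemma}\label{lem:cov}
If $F\geq0$ is non-increasing in each $c_i$, then $\E[Fw]\leq C_*\,\E[F]$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $F$ is bounded. Let $\E_i$ denote averaging over $c_i$, and put
$$\Lambda_1=\tfrac13+\tfrac16(\E_2+\E_3)+\tfrac13\E_2\E_3 .$$
Define $\Lambda_2$ and $\Lambda_3$ symmetrically. Consider the identity
$$1-\E_1\E_2\E_3=(1-\E_1)+(1-\E_2)\E_1+(1-\E_3)\E_1\E_2 .$$
Averaging it over the six orders of the coordinates gives
\begin{equation}\label{eq:tele}
w-C_*=\sum_i(1-\E_i)\Lambda_iw .
\end{equation}

We show that $\Lambda_1w$ is non-decreasing in $c_1$. Put $s=c_2+c_3$. Since $(1+c_2)(1+c_3)\geq0$, we have $c_2c_3\geq-1-s$. Therefore
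$$\frac{\partial w}{\partial c_1}=\frac{3+\frac34(3s-s^2+c_2c_3)}{(3-c_1-s)^2}\geq\frac34\,(1+s)\,\frac{3-s}{(3-c_1-s)^2}.$$
The last fraction is increasing in $s$, because its derivative has the sign of $3+c_1-s>0$. Replacing it by its value at $s=-1$ cannot increase the right-hand side, whatever the sign of $1+s$. Thus
$$\frac{\partial w}{\partial c_1}\geq\frac{3(1+s)}{(4-c_1)^2},\qquad\text{and so}\qquad\frac{\partial(\Lambda_1w)}{\partial c_1}\geq\frac{3(1+s/2)}{(4-c_1)^2}\geq0 .$$

Chebyshev's inequality for oppositely monotone functions of $c_1$ gives $\E[F\,(1-\E_1)\Lambda_1w]\leq0$. The same holds for the other two terms of~\eqref{eq:tele}.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:ineq}. Let $M=M(G)$ and $M'=\nu(\{\bpi\})$, and let $F$ be as in Lemma~\ref{lem:F}. Integrating $1-\gamma$ and $P$ against $\nu$, and using $W$-invariance, gives
\begin{align*}
1-G(1,0,0)&=2M'+\E[F],\\
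1+\tfrac34G(1,1,0)&=\tfrac74M+\tfrac74M'+\E[Fw].
\end{align*}
By Lemma~\ref{lem:cov} and the inequality $\frac74<2C_*$,
$$\tfrac74M'+\E[Fw]\leq C_*\bigl(2M'+\E[F]\bigr)=C_*\bigl(1-G(1,0,0)\bigr).$$
This proves the theorem.\qed

\section{Proof of Theorem~\ref{thm:main} for positive $\lambda$}\label{sec:pos}

Let $q=4$ and $0<\lambda\leq1/1000$, and take $\mu$ from Lemma~\ref{lem:select}. Lemma~\ref{lem:edge} gives $\eps=\eps(\mu)\leq1/3000$. By Theorem~\ref{thm:ineq} and Lemma~\ref{lem:face},
\begin{align*}
\tfrac74M(G_\mu)&\geq1+\frac34\Bigl(\frac5{21}-\frac{16}7\eps\Bigr)-1.76475\cdot\frac{2+4\eps}3\\
&\geq0.00207-4.07\,\eps\;>\;0.0007 .
\end{align*}
Hence $M(G_\mu)>1/2500$.

Decompose $\mu$ into components $\mu'$ that are ergodic for the parity-preserving translations. Almost every component is a Gibbs measure~\cite[Chapter 14]{georgii}. By the ergodic theorem, the average of $(-1)^xS_x$ over growing cubes converges in $L^2$ to $m(\mu')$. So $M(G_\mu)$ is the mean of $|m(\mu')|^2$, and some ergodic Gibbs measure has $|m(\mu')|\geq1/50$.

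Permuting the colours, or translating by $e_1$, takes ergodic Gibbs measures to ergodic Gibbs measures. A permutation acts on $m$ by a symmetry of the tetrahedron $\{v_i\}$, and the translation negates $m$. Together they generate the symmetry group of the cube with vertices $\pm v_i$. Every non-zero vector has at least six images under this group. We obtain six measures with distinct magnetisations, each of length at least $1/50$.

\begin{remark}
The same argument applies to $q=3$. There $G_\mu(1,1,0)\geq0$ by~\eqref{eq:mp}, and $G_\mu(1,0,0)\geq(1-\lambda)/(2+\lambda)$ by Lemma~\ref{lem:edge}. Theorem~\ref{thm:ineq} then gives long-range order for $0<\lambda\leq0.09$.
\end{remark}

\section{Proof of Theorem~\ref{thm:main} for $\lambda=0$}

Take $\lambda_n\downarrow0$, and let $\mu_n$ be a periodic Gibbs measure at $\lambda_n$ with $|m(\mu_n)|\geq1/50$, as found in Section~\ref{sec:pos}. Pass to a weakly convergent subsequence. Its limit $\mu_0$ is periodic and has $|m(\mu_0)|\geq1/50$.

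Let $\bar\mu_n$ be the average of $\mu_n$ and its translate by $e_1$. This is a translation-invariant Gibbs measure, so $\eps(\bar\mu_n)\to0$ by Lemma~\ref{lem:edge}. Thus $\mu_0$ lives on proper colourings. If a boundary configuration extends to a proper colouring of a finite region, then the conditional distribution on that region tends to the uniform one as $\lambda\to0$. It follows that $\mu_0$ is a Gibbs measure for $\lambda=0$.

Let $h_{\max}$ be the maximal entropy of a periodic measure on proper colourings. By averaging, it is attained by a translation-invariant measure. The variational principle gives
$$h(\mu_n)=h(\bar\mu_n)\geq h(\bar\mu_n)+3\eps(\bar\mu_n)\log\lambda_n\geq h_{\max}.$$
Entropy is upper semicontinuous, so $h(\mu_0)=h_{\max}$.

Almost every ergodic component of $\mu_0$ is therefore a Gibbs measure of maximal entropy. Since $m$ is affine, one of these has $|m|\geq1/50$. Its images under the symmetries in Section~\ref{sec:pos} give the six measures, and Theorem~\ref{thm:main} is proved.\qed

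\end{document}
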